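# Reverse sparse domination for singular integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, after a change of variable that respects local averages, every nontrivial singular integral of convolution type dominates every sparse operator. Hence the Hilbert transform, each Riesz transform, the Beurling transform and sparse operators have the same sharp estimates under all Muckenhoupt and bump conditions.

## 1. Introduction

This article asks how much is lost when a singular integral is replaced by a sparse operator
$$\mathcal A_{\mathcal S}f=\sum_{I\in\mathcal S}\langle |f|\rangle_I\mathbf 1_I .$$
Here $\langle\cdot\rangle_I$ is the average over $I$. A collection of dyadic cubes is *sparse* if its members contain pairwise disjoint subsets of at least half their measure. Unless we say otherwise, $\mathcal S$ consists of dyadic subintervals of $[0,1)$.

Let $U$ be a Calderón–Zygmund operator on $\mathbb R^d$ (bounded on $L^2$, with a standard kernel), or its maximal truncation. The sparse domination theorem [CR, La, LN] says that for bounded, compactly supported $f$,
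$$|Uf|\le C\sum_{i=1}^{C}\mathcal A_{\mathcal S_i}f\quad\text{a.e.},\tag{1.1}$$
where $C=C(U)$ and each $\mathcal S_i$ is a sparse subcollection of a dyadic lattice.

Sparse operators are simple enough to admit exact answers. For example, Holmes Fay, Rey and Škreb [HRS] computed the largest level sets of $\mathcal A_{\mathcal S}\mathbf 1_E$. But (1.1) goes in one direction only, and a lower bound for the model says nothing about a given singular integral. We prove a converse.

The case $f=1$ shows what form a converse must take. A singular integral annihilates constants, so $f$ has to be cut off by a set. The operator also knows nothing about $\mathcal S$, so $\mathcal S$ has to be built into a change of variable. It turns out that these two operations suffice, and that the change of variable can be chosen to respect the averages of all weights at once.

Here is a sample consequence. It holds for every Calderón–Zygmund operator covered by Theorem A below.

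**Corollary.** *Let $T$ be the Hilbert transform, a Riesz transform, the Beurling transform, or $(-\Delta)^{is}$ with real $s\neq0$. For large $K$, the best constants in*
$$\|Tf\|_{L^{1,\infty}(w)}\le N_1\|f\|_{L^1(w)},\qquad \|w\,Tf\|_{L^{1,\infty}}\le N_2\|f\|_{L^1(w)},\qquad [w]_{A_1}\le K,$$
*satisfy $N_1\approx K\log K$ and $N_2\approx K^2$. The first estimate remains sharp on characteristic functions.*

We call $T$, given by $\widehat{Tf}=m\hat f$, a *singular multiplier* if $m$ is bounded on $\mathbb R^n\setminus\{0\}$, if
$$\lim_{\delta\to0}\ \sup_{|\eta|\le\delta|\xi|}|m(\xi+\eta)-m(\xi)|=0,\tag{1.2}$$
and if at least one of the limits of $m$ at $0$ and at $\infty$ does not exist. Every nonconstant continuous symbol homogeneous of degree zero qualifies. We write $\widehat J$ for the dyadic parent of $J$.

**Theorem A.** *For every singular multiplier $T$ on $\mathbb R^n$ there is $c>0$ with the following property. Let $\mathcal S$ be finite and sparse, let $f\geq0$ be a bounded Borel function on $[0,1)$, and let $\varepsilon>0$. Then there are a Borel map $\tau:\mathbb R^n\to[0,1)$, a cube $R$, sets $A,G\subseteq R$, and a set $Z\subseteq[0,1)$ with $|Z|<\varepsilon$, such that:*

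*(i) For every cube $Q\subset\mathbb R^n$ there is a dyadic interval $J\subsetneq[0,1)$ such that, for all Borel $w\ge0$,*
$$\tfrac15\langle w\rangle_J\le\langle w\circ\tau\rangle_Q\le5\langle w\rangle_{\widehat J}.$$

*(ii) For all Borel $w\ge0$,*
$$c\int_{[0,1)\setminus Z}w\le\frac1{|R|}\int_Gw\circ\tau\le\frac1{|R|}\int_Rw\circ\tau\le2\int_0^1w.$$

*(iii) On $G$ we have*
$$|T(\mathbf 1_A\cdot f\circ\tau)|\ge c\,(\mathcal A_{\mathcal S}f)\circ\tau .$$

To state what this means for weights, consider the inequality
$$\|w_1\,Uf\|_{L^{p,q}(w_2)}\le N\,\|w_3f\|_{L^{p,r}(w_4)},\qquad 0<p<\infty,\quad 0<q,r\le\infty .\tag{1.3}$$
It includes strong, weak, restricted weak and mixed weak type estimates.

A *characteristic* is a map $\Phi$ from probability measures on $[0,\infty)^4$ to $[0,\infty]$ with one property: for every $C$ there is $D$ such that $\mu'\le C\mu$ implies $\Phi(\mu')\le D\,\Phi(\mu)$. For $\mathbf w=(w_1,\dots,w_4)$ set
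$$[\mathbf w]_\Phi=\sup_Q\Phi(\text{distribution of $\mathbf w$ on }Q).$$
The supremum runs over all cubes for weights on Euclidean space, and over dyadic intervals for weights on $[0,1)$.

Any sum of products of positive powers of rearrangement-invariant norms of functions of $\mathbf w$ is a characteristic. Pointwise relations such as $w_2=w_4$ are imposed by setting $\Phi=\infty$ when they fail. This covers $A_p$ for $1\le p<\infty$, its two-weight version, joint and separated bumps, and the condition $M_\Psi u\le Kv$ for any Orlicz maximal operator $M_\Psi$.

Fix $\Phi,p,q,r$. Let $\mathcal N_U(K)$ be the best constant in (1.3) over all $\mathbf w$ with $[\mathbf w]_\Phi\le K$ and all bounded, compactly supported $f$. Let $\mathcal N_{\rm sp}(K)$ be the corresponding constant for all sparse operators on $[0,1)$.

**Theorem B.** *Let $U$ be as in (1.1) and let $T$ be a singular multiplier, in any two dimensions. There is $C$, independent of $K$, such that*
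$$\mathcal N_U(K)\le C\,\mathcal N_{\rm sp}(CK)\qquad\text{and}\qquad\mathcal N_{\rm sp}(K)\le C\,\mathcal N_T(CK).$$
*The same holds if $f$ is restricted to characteristic functions throughout.*

The second inequality is the new one. It shows that an estimate of this kind for a single singular multiplier implies the same estimate for every Calderón–Zygmund operator in every dimension. It also shows that every counterexample for the model is a counterexample for each $T$.

For smooth symbols the hypothesis on $m$ is necessary, and a single test decides the matter.

**Theorem C.** *Suppose $|\partial^\beta m(\xi)|\le C_\beta|\xi|^{-|\beta|}$ for all $\beta$. The following are equivalent:*

*(a) $T$ is a singular multiplier;*

*(b) the conclusion of Theorem A holds for $T$;*

*(c) $\sup\{\|T\|_{L^2(w)}:[w]_{A_2}\le K\}$ is not $o(K)$ as $K\to\infty$.*

These results concern scalar weights and hold up to multiplicative constants. The $A_\infty$ and reverse Hölder constants are not characteristics in our sense, although (i) does control reverse Hölder constants of dyadically doubling weights.

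The proof of Theorem A has to overcome two difficulties. First, an odd kernel gains nothing on an interval where $f$ and the dual function are distributed alike. We show that on such intervals the sparse sum grows geometrically, so they can be discarded. Second, the remaining scales could cancel the gain. We therefore run two copies of the construction that differ only in the frequencies used at the intervals of $\mathcal S$, and subtract them. Both steps take place on a product of circles, in Section 2. Section 3 moves the construction to $\mathbb R^n$, and Section 4 verifies the theorems.

Earlier lower bounds treat one inequality at a time. For the Hilbert transform, Reguera and Thiele [RT] disproved the Muckenhoupt–Wheeden conjecture, and Criado and Soria [CS] extended their example to higher dimensions. The Hilbert transform cases of the Corollary, for general $f$, are [LNO], which followed [NRVV], and [LLOR]. The upper bounds are in [LOP] and [CIMPR]. Whether the logarithm is needed for characteristic functions was asked in [HRS]; that step only requires an old observation of Moon [M].

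Two general principles were known. Luque, Pérez and Rela [LPR] obtain lower bounds for the power of $[w]_{A_p}$ from unweighted norms. Laukkarinen and Lorist [LL] observe that weighted bounds imply sparse bounds with $L^r$ averages, $r>1$, and point out that this loses the dependence on the characteristic.

Several tools below are borrowed. Widely separated frequencies go back to Bourgain [B], and their use with general multipliers to [GMS]. Tilting a martingale by a bounded density appears in Treil [T]. Pausing a martingale near its discontinuities is a form of Nazarov's remodeling, as developed by Kakaroumpas and Treil [KT]. See also Stolyarov and Zatitskiy [SZ], who work with measure-valued martingales.

## 2. The martingale setting

In this section we prove a version of Theorem A on a product of circles $\mathbb T=\mathbb R/\mathbb Z$.

Write $T=T_1+iT_2$, where $T_1$ and $T_2$ preserve real functions. Both symbols satisfy (1.2), at least one of the two operators is singular, and $|Tg|\ge|T_ig|$ for real $g$. So we may assume that $m(-\xi)=\overline{m(\xi)}$.

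By a diagonal argument there are two sequences $\xi^+(i)$ and $\xi^-(i)$, both tending to $0$ or both to $\infty$, such that
$$m(j\,\xi^\pm(i))\to a_j^\pm\quad(j\in\mathbb Z\setminus\{0\}),\qquad a_1^+\ne a_1^-.\tag{2.1}$$
Let $T^\pm$ be the multipliers on $\mathbb T$ with symbols $a^\pm_j$, where $a_0^\pm=0$. They preserve real functions.

For an integer $\nu\ge3$ put
$$\varphi(t)=e^{2\pi i\lfloor\nu t\rfloor/\nu},\qquad\psi=(T^+-T^-)\varphi .$$
The spectra of $\varphi$ and $\psi$ lie in $1+\nu\mathbb Z$, and $\varphi\to e^{2\pi it}$ as $\nu\to\infty$. Hence we can fix $\nu$ so that
$$\int\psi=\int\psi\varphi=0,\qquad\alpha:=\int\psi\bar\varphi\ne0 .\tag{2.2}$$
Exchanging $+$ and $-$ if necessary, we assume $\operatorname{Re}\alpha\ge0$.

For the rest of the section, all intervals of $\mathcal S$ have generation less than $L$, and $f\ge0$ is constant on the intervals of generation $L$. We give each point a color in $\Gamma=\{0,1,2\}$, and equip $\Gamma$ with the uniform probability. Color 1 will carry $f$, the output will be observed on color 2, and color 0 is spare room.

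**Definition 2.1.** A *strategy* is a family $\zeta$ of functions $\zeta_I:I\times\Gamma\to\mathbb C$, indexed by dyadic intervals, such that:

1. $\zeta_I\equiv0$ unless $I\in\mathcal S$.
2. $|\zeta_I|\le\frac13$, $\zeta_I$ has mean zero, and each $\zeta_I(\cdot,\gamma)$ is constant on the intervals of generation $L$.
3. If $J\subsetneq I$ and $\zeta_J\not\equiv0$, then $\zeta_I$ is constant on $J\times\Gamma$.

The *drift* of $\zeta$ is
$$d_\zeta(y)=\sum_{I\ni y}\operatorname{Re}\big(\alpha\,z_I\,\overline{\zeta_I(y,2)}\big),\qquad\text{where }z_I=\tfrac13\langle f\,\zeta_I(\cdot,1)\rangle_I .$$

**Lemma 2.2.** *There are $c_1=c_1(T)>0$ and a finitely supported probability $\pi$ on strategies such that $\sum_\zeta\pi(\zeta)d_\zeta\ge c_1\mathcal A_{\mathcal S}f$ everywhere.*

*Proof.* Let $g\ge0$ be constant on the intervals of generation $L$. We first find a strategy with
$$\int d_\zeta\,g\ge c_1\int\mathcal A_{\mathcal S}f\cdot g=c_1\sum_{I\in\mathcal S}s_I,\qquad s_I:=\langle f\rangle_I\langle g\rangle_I|I| .\tag{2.3}$$

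Split $\mathcal S$ according to the parity of the number of ancestors in $\mathcal S$. Let $\mathcal S'$ be a part that carries at least half of $\sum s_I$. For $I\in\mathcal S'$, let $\operatorname{ch}(I)$ be the maximal members of $\mathcal S'$ strictly inside $I$, and let $E_I$ be the part of $I$ they leave uncovered.

By sparseness, the members of $\mathcal S$ strictly inside $I$ have total length at most $|I|$. They cover $I\setminus E_I$ at least twice, so $|E_I|\ge|I|/2$.

Set $\zeta_I\equiv0$ unless $I\in\mathcal S'$ and $s_I>0$. In that case define, for $J\in\operatorname{ch}(I)$,
$$p_J=\frac{\int_Jf}{\int_If},\qquad q_J=\frac{\int_Jg}{\int_Ig},\qquad\theta_I=1-\sum_{J\in\operatorname{ch}(I)}\min(p_J,q_J).$$
Let $\kappa=1/15$ and $\beta=e^{\pm i\pi/3}$, with the sign chosen so that $\operatorname{Im}\alpha\operatorname{Im}\beta\ge0$. Put

- $\zeta_I=\kappa$ on $E_I\times\{1\}$, and on $J\times\Gamma$ when $p_J>q_J$;
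- $\zeta_I=\kappa\beta$ on $E_I\times\{2\}$, and on $J\times\Gamma$ when $p_J\le q_J$.

On $E_I\times\{0\}$ let $\zeta_I$ be the constant that makes the mean zero. This set is at least a sixth of $I\times\Gamma$, so the constant has modulus at most $5\kappa=\frac13$. Thus $\zeta$ is a strategy.

Let $u=1-\sum_{p_J\le q_J}p_J$ and $v=\sum_{p_J>q_J}q_J$, so that $u-v=\theta_I$. The contribution of $I$ to $\int d_\zeta g$ is
$$\tfrac13\kappa^2s_I\operatorname{Re}(\alpha X),\qquad X=\big(u+\beta(1-u)\big)\big(v+\bar\beta(1-v)\big).$$
Expanding gives $\operatorname{Re}X\ge\frac12$ and $\operatorname{Im}X=-\theta_I\operatorname{Im}\beta$. Hence $\operatorname{Re}(\alpha X)\ge\frac12|\alpha|\theta_I$, and
$$\int d_\zeta g\ge\frac{\kappa^2|\alpha|}6\sum_{I\in\mathcal S'}\theta_Is_I ,\tag{2.4}$$
where terms with $s_I=0$ are read as zero.

The factors $\theta_I$ may be small. However, by the Cauchy–Schwarz inequality,
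$$1-2\theta_I\le(1-\theta_I)^2\le\Big(\sum_J\sqrt{p_Jq_J}\Big)^2\le\frac{|I|}2\sum_J\frac{p_Jq_J}{|J|}=\frac1{2s_I}\sum_{J\in\operatorname{ch}(I)}s_J .$$
Multiply by $s_I$ and sum over $\mathcal S'$. Each $J$ has at most one parent, so $\sum_{\mathcal S'}\theta_Is_I\ge\frac14\sum_{\mathcal S'}s_I$. With (2.4) this proves (2.3) for $c_1=\kappa^2|\alpha|/48$.

Only finitely many strategies arise as $g$ varies, and $d_\zeta-c_1\mathcal A_{\mathcal S}f$ is constant on the intervals of generation $L$. The minimax theorem for finite games now gives $\pi$. ∎

We turn $\pi$ into a random experiment. Choose independently a strategy $\zeta$ with law $\pi$, a uniform sign $\sigma\in\{+,-\}$, and a uniform point $(Y,\gamma)\in[0,1)\times\Gamma$. Let $I_j$ be the dyadic interval of generation $j$ containing $Y$. Given all these, choose independent $\nu$-th roots of unity $\omega_0,\dots,\omega_{L-1}$ with
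$$\mathbb P(\omega_j=\omega\mid\zeta,\sigma,Y,\gamma)=\frac1\nu\Big(1+\operatorname{Re}\big(\omega\,\zeta_{I_j}(Y,\gamma)\big)\Big).\tag{2.5}$$

Put $N=3L+2$. The outcomes are revealed in the following order, where $0\le j<L$.

| Time | Revealed |
|---|---|
| $1$ | $(\zeta,\sigma)$ |
| $3j+2$ | $\omega_j$ if $\sigma=+$, otherwise nothing |
| $3j+3$ | $\omega_j$ if $\sigma=-$, otherwise nothing |
| $3j+4$ | $I_{j+1}$ |
| $N$ | $\gamma$ |
| $N+i$, $i\geq1$ | $I_{L+i}$ |

A *history* is a list of outcomes up to some time that has positive probability. Its *interval* is the last $I_j$ revealed, initially $[0,1)$.

**Lemma 2.3.** *Given a history with interval $I$, the density of $Y$ lies between $\frac12\mathbf 1_I/|I|$ and $2\cdot\mathbf 1_I/|I|$. Given the history just before $\omega_j$ is revealed, $\omega_j$ is uniform. Revealing it changes the conditional expectation of*
$$F=f(Y)\mathbf 1_{\{\gamma=1\}}$$
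*by $\operatorname{Re}(z_{I_j}\omega_j)$.*

*Proof.* By Bayes' rule, on the set of values still possible, the density of $(Y,\gamma)$ is proportional to the product of $1+\operatorname{Re}(\omega_l\zeta_{I_l})$ over the revealed $\omega_l$. By property 3, every factor is constant there except possibly the last one with $\zeta_{I_l}\not\equiv0$. That factor lies in $[\frac23,\frac43]$, which gives the first claim.

If $\zeta_{I_j}\equiv0$, the other claims are immediate. Otherwise property 3 shows that $(Y,\gamma)$ is uniform on $I_j\times\Gamma$ just before $\omega_j$ is revealed. Since $\zeta_{I_j}$ has mean zero, $\omega_j$ is uniform and the new relative density is exactly $1+\operatorname{Re}(\omega_j\zeta_{I_j})$. ∎

We realize the experiment on $\mathbb T^{\mathbb N}$. Given the history up to time $k-1$, divide $[0,1)$ into consecutive half-open arcs whose lengths are the conditional probabilities of the outcomes at time $k$. The coordinate $t_k$ selects the outcome.

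Outcomes are listed in a fixed order. Roots of unity are listed by argument. At time 1 the pairs $(\zeta,+)$ come first, followed by the pairs $(\zeta,-)$ in the same order. By Lemma 2.3,
$$\omega_j=\varphi(t_j^*),\qquad\text{where }t_j^*=t_{3j+2}\text{ if }\sigma=+,\quad t_j^*=t_{3j+3}\text{ if }\sigma=-.$$

Both $F$ and $S:=\mathcal A_{\mathcal S}f(Y)$ depend only on $t_1,\dots,t_N$. For $k\le N$ let $\sigma_k=-$ if $3\mid k$, and $\sigma_k=+$ otherwise.

Let $\mathbf T$ be the multiplier on $\mathbb T^N$ that kills constants and multiplies $e^{2\pi i\,j\cdot t}$ by $a^{\sigma_k}_{j_k}$, where $j_k$ is the last nonzero entry of $j\in\mathbb Z^N$. Its norm on $L^2$ is at most $\|m\|_\infty$. With $F_k=\mathbb E(F\mid t_1,\dots,t_k)$ we have
$$\mathbf TF=\sum_{k=1}^NT^{\sigma_k}(F_k-F_{k-1}),\tag{2.6}$$
where the $k$-th operator acts in the variable $t_k$.

**Proposition 2.4.** *There is $c_0=c_0(T)>0$ such that, for every $b\in\mathbb C$,*
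$$\mathbb P\big(|b+\mathbf TF|\ge3c_0S\ \big|\ Y\big)\ge c_0\quad\text{a.s.}$$

*Proof.* Let $\iota$ be the map that adds $\frac12$ to $t_1$ and exchanges $t_{3j+2}$ with $t_{3j+3}$ for every $j<L$. It preserves measure, flips $\sigma$, and fixes $\zeta$, $Y$, $\gamma$ and every $t_j^*$.

In (2.6) the term $k=1$ vanishes, because $(Y,\gamma)$ is independent of $(\zeta,\sigma)$. The terms $k=3j+4$ and $k=N$ are invariant under $\iota$. By Lemma 2.3, the terms $3j+2$ and $3j+3$ add up to $\operatorname{Re}\big(z_{I_j}(T^\sigma\varphi)(t_j^*)\big)$. Therefore
$$|\mathbf TF-(\mathbf TF)\circ\iota|=|D|,\qquad D=\sum_{j<L}\operatorname{Re}\big(z_{I_j}\psi(t_j^*)\big).\tag{2.7}$$

Given all outcomes, $t_j^*$ is uniform on the arc where $\varphi=\omega_j$. So by (2.5) its density given $(\zeta,\sigma,Y,\gamma)$ is $1+\operatorname{Re}(\varphi\,\zeta_{I_j}(Y,\gamma))\le\frac43$. From (2.2) and Lemma 2.2,
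$$\mathbb E(D\mid Y,\gamma=2)=\tfrac12\sum_\zeta\pi(\zeta)d_\zeta(Y)\ge\tfrac12c_1S .$$
Also $|z_I|\le\frac19\langle f\rangle_I$, and $z_I=0$ for $I\notin\mathcal S$. Minkowski's inequality gives
$$\mathbb E(D^2\mid Y,\gamma=2)^{1/2}\le\|\psi\|_2\,S .$$
By the Paley–Zygmund inequality, and since $\mathbb P(\gamma=2\mid Y)=\frac13$,
$$\mathbb P\big(|D|\ge\tfrac14c_1S\ \big|\ Y\big)\ge\frac{c_1^2}{48\|\psi\|_2^2}.$$
On this event, (2.7) shows that $|b+\mathbf TF|\ge\frac18c_1S$ holds at $t$ or at $\iota(t)$. As $\iota$ preserves the measure and $Y$, the proposition follows. ∎

## 3. Constructing the map $\tau$

In this section we define $\tau$ by substituting $t_k=\xi_k\cdot x$ in a slightly modified experiment.

A *box* in $\mathbb T^k$ is a product of arcs. A *step function* is a finite linear combination of indicators of boxes, with coefficients in a normed space.

Let $\mathcal S$ and $f$ be as in Theorem A, and fix $0<\delta<1/20$. Choose $L$ larger than all generations in $\mathcal S$, and so large that the function $f_L$ obtained by averaging $f$ over the intervals of generation $L$ satisfies $\|f-f_L\|_2\le\delta$. Note that $\mathcal A_{\mathcal S}f_L=\mathcal A_{\mathcal S}f$. Apply Section 2 to $f_L$, and then fix:

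- a trigonometric polynomial $P$ on $\mathbb T^N$ with $\|F-P\|_2\le\delta$;
- a step function $V$ with $|V-\mathbf TP|\le\delta$ everywhere;
- a finite partition of $\mathbb T^N$ into boxes on which $V$ and $S$ are constant, and the finite family $\mathcal W$ of all unions of these boxes;
- an integer $M\ge1/\delta$.

Nearby points of the torus can have unrelated histories, which would destroy (i). We prevent this by pausing near discontinuities.

Define history-valued functions $h_k$ on $\mathbb T^k$, each constant on the boxes of a finite partition, as follows. Let $h_0$ be the empty history. Given $h_{k-1}$, choose a finite set $B_k\subset\mathbb T$ such that $h_{k-1}$ is locally constant at every point with no coordinate in $B_k$. Choose a finite union of open arcs $O_k\supseteq B_k$ with $|O_k|\le\delta4^{-k}$.

If $t_j\in O_k$ for some $j<k$, we say that $t$ *pauses* at time $k$, and set $h_k=h_{k-1}$. Otherwise $h_k$ extends $h_{k-1}$ by one outcome, selected by $t_k$ according to the rule of Section 2.

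The points that ever pause have measure at most $\delta$. At all other points $h_k$ is the history of Section 2.

**Lemma 3.1.** *Every point of $\mathbb T^{k-1}$ has a neighborhood $O$ and a history $h$ such that, on $O\times\mathbb T$, every value of $h_k$ is $h$ or a one-step extension of $h$.*

*Proof.* This is clear for $k=1$, and at points where $h_{k-1}$ is locally constant. Any other point has a coordinate in the open set $O_k$. Near such a point $h_k=h_{k-1}$, and the claim follows by induction. ∎

Let $\rho_k(t)\in L^\infty([0,1))$ be the density of $Y$ given the history $h_k(t)$. This is a step function, $\rho_0=1$, and $\int\rho_k\,dt_k=\rho_{k-1}$. For $W\in\mathcal W$ define another martingale of step functions by
$$\rho_k^W=\mathbf 1_W\rho_k\quad(k\ge N),\qquad\rho_k^W=\int\mathbf 1_W\rho_N\,dt_{k+1}\cdots dt_N\quad(k<N).$$
Since pauses have probability at most $\delta$, every Borel set $E$ satisfies
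$$\Big|\int_E\rho_0^W-\mathbb P(t\in W,\ Y\in E)\Big|\le\delta .\tag{3.1}$$

Given frequencies with $0<|\xi_1|\le|\xi_2|\le\cdots$, write $\Theta(x)=(\xi_k\cdot x\bmod1)_{k\ge1}$ and $\xi_0=0$. We denote the side length of $Q$ by $\ell(Q)$.

**Lemma 3.2.** *Let $\phi$ be a step function on $\mathbb T^k$ with $\int\phi\,dt_k=0$. For every cube $Q$,*
$$\|\langle\phi\circ\Theta\rangle_Q\|\le C_{\phi,n}\,\frac{\ell(Q)^{-1}+|\xi_{k-1}|}{|\xi_k|}.$$

*Proof.* It suffices to treat $\phi=\mathbf 1_B(t_1,\dots,t_{k-1})(\mathbf 1_O(t_k)-|O|)$, with $B$ a box and $O$ an arc. Divide $Q$ into congruent cubes of side $\ell'$, where
$$\sqrt n\,\ell'|\xi_{k-1}|\le1,\qquad 1/\ell'\le\ell(Q)^{-1}+\sqrt n|\xi_{k-1}|.$$
In each of them, the preimage of $B$ is a disjoint union of at most $2^{k-1}$ convex sets. On any segment parallel to $\xi_k$, the integral of $\mathbf 1_O(\xi_k\cdot x)-|O|$ has modulus at most $1/|\xi_k|$. By Fubini's theorem, the average over each small cube is at most $C_n2^k/(\ell'|\xi_k|)$ in modulus. ∎

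**Proposition 3.3.** *There are numbers $\Lambda_k\ge2$ with $\Lambda_1\geq M$, frequencies $\xi_k$, and a cube $R$, such that*
$$\ell(R)|\xi_1|\ge\Lambda_1^2,\qquad|\xi_k|\ge\Lambda_k^2|\xi_{k-1}|\quad(k\ge2),\tag{3.2}$$
*and the following hold.*

*(F1) Every subset of $\mathbb T^{k-1}$ of diameter at most $\sqrt n/\Lambda_k$, in the maximum metric, lies in one of the neighborhoods of Lemma 3.1.*

*(F2) If $W\in\mathcal W$ and $\ell(Q)|\xi_k|\ge\Lambda_k$, then $\|\langle(\rho_k^W-\rho_{k-1}^W)\circ\Theta\rangle_Q\|_\infty\le\delta2^{-k}$.*

*(F3) $\langle|F-P|^2\circ\Theta\rangle_R\le3\delta^2$.*

*(F4) $\big\|T(\mathbf 1_R\,P\circ\Theta)-\widehat P(0)\,T\mathbf 1_R-\mathbf 1_R\,(\mathbf TP)\circ\Theta\big\|_2\le\delta|R|^{1/2}$.*

*Proof.* We first choose the $\Lambda_k$, using estimates that hold for all frequencies and all $R$ satisfying (3.2).

For large $\Lambda_k$, (F1) follows from Lebesgue's number lemma and (F2) from Lemma 3.2. For (F3), majorize $|F-P|^2$ everywhere by a step function of integral at most $2\delta^2$. Then apply Lemma 3.2 to the $N$ martingale differences of this step function.

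For (F4), let $j\ne0$ lie in the spectrum of $P$, with last nonzero entry $j_k$. Put $\lambda=\sum_ij_i\xi_i$ and $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$. By Plancherel's theorem,
$$\frac{\|T(\mathbf 1_Re_\lambda)-m(j_k\xi_k)\mathbf 1_Re_\lambda\|_2^2}{|R|}=\int\Big|m\Big(\lambda+\frac\eta{\ell(R)}\Big)-m(j_k\xi_k)\Big|^2\,|\widehat{\mathbf 1_{[0,1]^n}}(\eta)|^2\,d\eta .$$
By (3.2), the two arguments of $m$ differ by at most $(\|j\|_1+|\eta|)|\xi_k|/\Lambda_k^2$. So (1.2) and dominated convergence make the integral as small as we like, uniformly in the frequencies, once $\Lambda_k$ is large. Fix the $\Lambda_k$ accordingly.

It remains to make $m(j_k\xi_k)$ close to $a_{j_k}^{\sigma_k}$ for the finitely many $j$ involved. By (2.1) it suffices to take $\xi_k$, for $k\le N$, far out in the sequence $\xi^{\sigma_k}(i)$. This is compatible with (3.2): choose $\xi_1,\dots,\xi_N$ in that order if the sequences tend to $\infty$, and in the reverse order if they tend to $0$. Finally, choose $R$ and the $\xi_k$ with $k>N$ subject only to (3.2). ∎

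Suppose $\ell(Q)|\xi_1|\ge1$. Integrating along the coordinate in which $\xi_j$ is largest shows that $\xi_j\cdot x\in O_k$ on a proportion at most $(1+\sqrt n)|O_k|$ of $Q$. This has two consequences. First,
$$|\{x\in R:\Theta(x)\text{ ever pauses}\}|\le(1+\sqrt n)\,\delta\,|R| .\tag{3.3}$$
Second, by the Borel–Cantelli lemma, $\Theta(x)$ pauses only finitely often for almost every $x\in\mathbb R^n$.

For such $x$ the intervals of $h_k(\Theta(x))$ shrink to a point, and we define $\tau(x)$ to be that point. On the remaining null set put $\tau=0$. Viewing the color $\gamma$ of Section 2 as a function on $\mathbb T^N$, we set
$$A=\{x\in R:\gamma(\Theta(x))=1\},\qquad\tilde f=\mathbf 1_A\cdot f\circ\tau,$$
$$G=\{x\in R:|T\tilde f(x)|\ge c_0\,\mathcal A_{\mathcal S}f(\tau(x))\}.$$

## 4. Verifying the estimates

Property (iii) holds by the definition of $G$. We check (i) and (ii), and then deduce the weighted results.

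### 4.1. Averages over cubes

For a cube $Q$, let $k(Q)$ be the last $k\geq1$ with $\ell(Q)|\xi_k|<\Lambda_k$, or $0$ if there is none. It is finite by (3.2).

**Lemma 4.1.** *For $W\in\mathcal W$, the measure*
$$\mu_{Q,W}(E)=\frac{|\{x\in Q:\Theta(x)\in W,\ \tau(x)\in E\}|}{|Q|}$$
*has a density, which differs from $\langle\rho^W_{k(Q)}\circ\Theta\rangle_Q$ by at most $\delta$ in $L^\infty$.*

*Proof.* For almost every $x$, the densities $\rho_k(\Theta(x))$ converge weakly to the point mass at $\tau(x)$. Hence $\langle\rho_k^W\circ\Theta\rangle_Q\to\mu_{Q,W}$ weakly. By (F2), the increments of this sequence after time $k(Q)$ have $L^\infty$ norms adding up to at most $\delta$. ∎

In particular, preimages of null sets under $\tau$ are null. So for almost every $x$, the point $\tau(x)$ is not a dyadic endpoint and lies in the interval of every $h_k(\Theta(x))$. We reset $\tau=0$ on the null set where it equals $1$.

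Write $\mu_Q$ for $\mu_{Q,W}$ with $W=\mathbb T^N$. If $k(Q)=0$, the density of $\mu_Q$ is within $\delta$ of $1$. This gives (i) with $\widehat J=[0,1)$. It also gives the upper bound in (ii), because $k(R)=0$.

Now let $k=k(Q)\ge1$. Then $\ell(Q)|\xi_{k-1}|\le1/\Lambda_k$. By (F1) there is a history $h$ such that, for all $x\in Q$, $h_k(\Theta(x))$ is $h$ or a one-step extension of $h$. Let $I$ be the interval of $h$. Then $\mu_Q$ is carried by $I$, and the interval of each $h_k(\Theta(x))$ is $I$ or one of its halves $I_\pm$. By Lemma 2.3,
$$\tfrac12\varrho\le\langle\rho_k\circ\Theta\rangle_Q\le2\varrho,\qquad\varrho=(1-s)\frac{\mathbf 1_{I_-}}{|I_-|}+s\frac{\mathbf 1_{I_+}}{|I_+|},$$
for some $s\in[0,1]$. Let $J$ be a half with coefficient at least $\frac12$. Since $|I|\le1$, Lemma 4.1 gives
$$\Big(\frac14-\delta\Big)\frac{\mathbf 1_J}{|J|}\le\frac{d\mu_Q}{dy}\le(4+\delta)\frac{\mathbf 1_I}{|I|}.$$
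This proves (i).

### 4.2. The size of $G$

In this subsection $\|\cdot\|_R$ is the $L^2$ norm for normalized measure on $R$. Implied constants may depend on $T$, $n$, $\mathcal S$ and $f$, but not on $\delta$ or on the objects chosen after it. Divide $R$ into $M^n$ congruent cubes $R_i$. Since $\Lambda_1\ge M$, we have $k(R_i)=0$.

**Lemma 4.2.** *There is a function $b$, equal to a constant $b_i$ on each $R_i$, such that*
$$\|T\tilde f-b-V\circ\Theta\|_R=O(\delta^{1/2}).$$

*Proof.* At almost every point of $R$ that never pauses,
$$\tilde f-F\circ\Theta=\mathbf 1_A\cdot(f-f_L)\circ\tau .$$
The upper bound in (ii), together with (3.3) and (F3), gives $\|\tilde f-P\circ\Theta\|_R=O(\delta^{1/2})$. Put $b^*=\widehat P(0)T\mathbf 1_R$. By the $L^2$ boundedness of $T$ and (F4),
$$\|T\tilde f-b^*-V\circ\Theta\|_R=O(\delta^{1/2}).$$
Let $b_i=\langle b^*\rangle_{R_i}$. Since $T$ commutes with translations and $|\widehat P(0)|\le\|f\|_\infty+1$,
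$$\int_R|b^*-b|^2\le2^n\sup_z\|b^*(\cdot+z)-b^*\|_2^2\lesssim\sup_z\|\mathbf 1_R(\cdot+z)-\mathbf 1_R\|_2^2\lesssim\frac{|R|}M,$$
where the suprema run over $|z|_\infty\le\ell(R)/M$. As $M\ge1/\delta$, the lemma follows. ∎

Let $\lambda_0$ be the least positive value of $\mathcal A_{\mathcal S}f$, or $1$ if there is none. Put
$$W_i=\{t\in\mathbb T^N:|b_i+V|\ge2c_0S\}\in\mathcal W .$$
We have $\|V-\mathbf TF\|_2=O(\delta)$, so $|V-\mathbf TF|\le c_0\lambda_0$ outside a set of measure $O(\delta)$. Proposition 2.4 therefore gives
$$\mathbb P(t\in W_i,\ Y\in E)\ge c_0|E|-O(\delta),$$
uniformly over Borel sets $E$. By (3.1) and Lemma 4.1, the same lower bound holds for $\mu_{R_i,W_i}(E)$.

Suppose that $x\in R_i$ never pauses, that $\Theta(x)\in W_i$, and that $|T\tilde f-b-V\circ\Theta|\le c_0\lambda_0$ at $x$. Apart from a null set we then have $S(\Theta(x))=\mathcal A_{\mathcal S}f(\tau(x))$. This number is $0$ or at least $\lambda_0$, so $x\in G$.

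By (3.3) and Lemma 4.2, the first and third of these conditions fail on a proportion $O(\delta)$ of $R$. Averaging over $i$, we get
$$\frac{|G\cap\tau^{-1}(E)|}{|R|}\ge c_0|E|-O(\delta).\tag{4.1}$$

The left side is an absolutely continuous measure in $E$. Let $Z$ be the set where its density is less than $c_0/2$. Taking $E=Z$ in (4.1) gives $|Z|=O(\delta)$, which is less than $\varepsilon$ if $\delta$ was chosen small enough. This is the lower bound in (ii), and Theorem A holds with $c=c_0/2$. ∎

### 4.3. Reducing the weighted results to Theorem A

*Proof of Theorem B.* We start with the second inequality. Let $\mathbf w$ be given on $[0,1)$ with $[\mathbf w]_\Phi\le K$. By monotone convergence we may take $\mathcal S$ finite, and we may assume $f\ge0$.

Apply Theorem A. By (i), $[\mathbf w\circ\tau]_\Phi\le CK$. Applying (ii) to $w_4\mathbf 1_{\{w_3f>\lambda\}}$ for each $\lambda$ gives
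$$\|(w_3\circ\tau)\tilde f\|_{L^{p,r}(w_4\circ\tau)}\le(2|R|)^{1/p}\|w_3f\|_{L^{p,r}(w_4)}.$$
Applying (ii) to $w_2\mathbf 1_{\{w_1\mathcal A_{\mathcal S}f>\lambda\}}$ and using (iii) gives
$$\|(w_1\circ\tau)T\tilde f\|_{L^{p,q}(w_2\circ\tau)}\ge c\,(c|R|)^{1/p}\|\mathbf 1_{Z^c}\,w_1\mathcal A_{\mathcal S}f\|_{L^{p,q}(w_2)}.$$
The factors $|R|^{1/p}$ cancel, and we obtain
$$\|\mathbf 1_{Z^c}\,w_1\mathcal A_{\mathcal S}f\|_{L^{p,q}(w_2)}\le C\,\mathcal N_T(CK)\,\|w_3f\|_{L^{p,r}(w_4)}.$$
Along $\varepsilon=2^{-i}$ we have $\mathbf 1_{Z^c}\to1$ almost everywhere, so Fatou's lemma removes $Z$.

The first inequality is routine. By (1.1) and monotone convergence, it suffices to bound the operator of a finite sparse collection of dyadic subcubes of one cube $Q_0\subset\mathbb R^d$. Interleaving binary digits identifies $Q_0$, with normalized measure, with $[0,1)$. Dyadic cubes become dyadic intervals. Every dyadic interval corresponds to a set that fills at least $2^{-d}$ of some cube, so $[\mathbf w]_\Phi$ grows by at most a constant factor. The definition of $\mathcal N_{\rm sp}$ now applies.

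Both arguments send characteristic functions to characteristic functions. ∎

*Proof of the Corollary.* The upper bounds hold for all Calderón–Zygmund operators [LOP, CIMPR]. For the Hilbert transform $H$ we have $N_1\gtrsim K\log K$ [LNO] and $N_2\gtrsim K^2$ [LLOR]. Theorem B with $U=H$, applied to $\mathbf w=(1,w,1,w)$ and to $\mathbf w=(w,1,w,1)$, transfers these bounds to sparse operators and then to $T$.

For characteristic functions we argue as in [M]. Let $\mathcal S$ be finite and $0\le f\le1$, and choose sets $E_i$ with $\mathbf 1_{E_i}\to f$ weak-$*$ in $L^\infty([0,1))$. Then $\mathcal A_{\mathcal S}\mathbf 1_{E_i}\to\mathcal A_{\mathcal S}f$ uniformly, and $\int_{E_i}w\to\int fw$. So the restricted and unrestricted weak type constants of the model coincide, and the last statement of Theorem B finishes the proof. ∎

*Proof of Theorem C.* Theorem A shows that (a) implies (b). The proof of Theorem B uses only (b), and power weights show that the linear $A_2$ bound is attained by $H$ [Bu]. So (b) implies (c).

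Suppose (a) fails. Condition (1.2) is automatic here, so $m$ has limits $m_0$ and $m_\infty$ at $0$ and $\infty$. Take $\chi\in C_c^\infty$ equal to $1$ near the origin, and put
$$m^\delta(\xi)=(m(\xi)-m_0)\chi(\xi/\delta)+(m(\xi)-m_\infty)(1-\chi(\delta\xi)).$$
Each seminorm $\sup|\xi|^{|\beta|}|\partial^\beta m^\delta|$ is bounded uniformly in $\delta$, and $\|m^\delta\|_\infty\to0$ as $\delta\to0$. Interpolating derivatives on dyadic annuli shows that each seminorm tends to $0$. Hence the Calderón–Zygmund constants of the multiplier $m^\delta$ tend to $0$. By the $A_2$ theorem [H], its norm on $L^2(w)$ is at most $\eta_\delta[w]_{A_2}$, where $\eta_\delta\to0$.

The symbol $m-m^\delta$ is a constant plus a $C_c^\infty$ function. Convolution with a Schwartz function is dominated by a summable combination of averages over balls of fixed radii. Each such average has norm at most $C_n[w]_{A_2}^{1/2}$ on $L^2(w)$. Thus
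$$\|T\|_{L^2(w)}\le\eta_\delta[w]_{A_2}+C_\delta[w]_{A_2}^{1/2}$$
for every small $\delta$, and (c) fails. ∎
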